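\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exs}[thm]{Examples}

\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\bb}{\mathfrak b}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Rationally isotropic regular quadrics\\ are locally isotropic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The isotropy theorem of Panin and Pimenov \cite{PP3} is proved for all regular
semi-local domains. It was known for those containing $1/2$ \cite{Tu}. Here nothing
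is assumed about the characteristic, the residue fields or the ramification.
The smoothness of the quadric is weakened as well.

Namely, let $R$ be a regular semi-local domain with fraction field $K$, and let $q$ be
a quadratic form on $R^n$ whose projective quadric is a regular scheme. For $n\ge4$
suppose that no closed fibre of the quadric is a pair of distinct rational
hyperplanes. If $q$ is isotropic over $K$, then $q$ vanishes on a unimodular vector of
$R^n$. Every smooth quadric satisfies both hypotheses, and neither of them can be omitted.
\end{abstract}

\section{Introduction}

Let $R$ be a regular semi-local domain and $K$ its fraction field. A \emph{closed fibre}
of an $R$-scheme $V$ is a fibre over a maximal ideal. Let $V^{sm}$ be the locus where
$V$ is smooth over $R$. Denote by $\iota(V)\subset\ZZ$ the ideal generated by the degrees
of those finite \'etale $R$-schemes which admit an $R$-morphism to $V^{sm}$.

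Let $q$ be a non-zero quadratic form on $R^n$, $n\ge2$, with polar form
$b(v,w)=q(v+w)-q(v)-q(w)$, and put $Q=\{q=0\}\subset\Pro^{n-1}_R$. A \emph{smooth zero}
of $q$ over an $R$-algebra $S$ is a vector $v\in S^n$ such that $q(v)=0$ and
$b(v,-)\colon S^n\to S$ is onto. Such a vector is unimodular. For semi-local $S$ it exists
if and only if $q_S$ splits off a hyperbolic plane, that is, $q_S=xy+q''(z)$ in suitable
coordinates $(x,y,z)\in S\times S\times S^{n-2}$.

\begin{prop}\label{index}
Let $V$ be a regular scheme, flat and projective over $R$, such that $V^{sm}$ is dense in
every closed fibre. Then $\iota(V)$ contains the degree of every closed point of $V_K$.
\end{prop}

The Proposition is the geometric part of our main result.

\begin{thm}[Main]\label{main}
Suppose that the scheme $Q$ is regular. If $n\ge4$, suppose also that no closed fibre of
$Q$ is a union of two distinct hyperplanes defined over the residue field.
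Then $Q(K)\ne\emptyset$ implies $Q(R)\ne\emptyset$.
\end{thm}

For non-degenerate forms and $1/2\in R$ the question is due to
Colliot-Th\'el\`ene \cite{CT}. Under these assumptions it was answered by Panin \cite{Pa},
Panin--Pimenov \cite{PP2} and Scully \cite{Sc} for rings containing a field, by Panin and
Gaidai-Turlov \cite{PG} for rings geometrically regular over a discrete valuation ring, and
by Tursunbaev \cite{Tu} in general. The version for smooth quadrics, without $1/2$, is
proved in \cite{PP3} for rings which contain a field and have infinite residue fields.

The proof in \cite{Tu} starts from Gabber's regular alteration of odd degree, which is
available only if $2$ is invertible. We start instead from a birational model with complete
intersection singularities, constructed in Appendix C, and then move it as in \cite{Tu}.
For other projective homogeneous schemes having a $K$-point, Proposition \ref{index} gives
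points over \'etale covers with coprime degrees. We do not prove that they have an $R$-point.

\begin{proof}[Proof of the Main Theorem]
We may assume that $R$ is not a field. By Lemma \ref{fibre}, over the residue field $k$ of
every maximal ideal we have $q_k=xy+q''_k(z)$. In particular $q_k\ne0$, so $Q$ is flat over
$R$. The non-smooth locus of $Q_k$ lies in $\{x=y=0\}$, so $Q^{sm}$ is dense in $Q_k$.

The case $n\le3$ is Lemma \ref{small}. If $n\ge4$, then $q''_k\ne0$ by hypothesis.
Proposition \ref{index} gives $1\in\iota(Q)$. Hence $Q^{sm}(S)\neq\emptyset$ for some finite
\'etale $R$-algebra $S$ of odd degree. As $S$ is semi-local, $q$ has a smooth zero over $S$.
By Lemma \ref{springer} it has one over $R$.
\end{proof}

\begin{cor}\label{smooth}
Let $R$ be any regular semi-local domain and let $Q$ be smooth over $R$. If $q$ is isotropic
over $K$, then $q(v)=0$ for a unimodular $v\in R^n$.
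\end{cor}

Indeed, $Q$ is then regular, and a pair of hyperplanes is singular for $n\ge3$.
The next Corollary applies to units and also to regular parameters.

\begin{cor}\label{values}
Let $q_0$ be a quadratic form on $R^m$ with non-degenerate polar form. Let $a\in R$ lie in
the square of no maximal ideal. If $a$ is a value of $q_0$ over $K$, then it is a value of
$q_0$ over $R$.
\end{cor}

\begin{proof}
For $m=1$ use the normality of $R$. For $m\ge2$ put $q(v,\lambda)=q_0(v)-a\lambda^2$.
The only possible non-smooth point of a closed fibre of $Q$ is $(0:1)$. There the local
equation $q_0(v)-a$ is not in the square of the maximal ideal. So $Q$ is regular, and no
section of $Q$ passes through that point. For $m\ge3$ the polar form has rank at least $3$
on each fibre, which excludes pairs of hyperplanes. By the Main Theorem $q$ has a smooth
zero over $R$, so $q=xy+q''(z)$.

By Lemma \ref{lift} it remains to find, over each residue field $k$, a smooth zero with
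$\lambda\ne0$, having $x\ne0$ in case $q''_k=0$. If $q''_k=0$, the $z$-space is the radical of
$b_k$, hence is the $\lambda$-axis, and some vector $(1,0,z)$ will do. Otherwise take any
smooth zero. If it has $\lambda=0$, then $(q_0)_k$ contains a hyperbolic plane. So
$q_0(v)=a$ for some non-zero $v\in k^m$, and we take $(v,1)$.
\end{proof}

\begin{exs}\label{sharp}
Both hypotheses of the Main Theorem are needed.

(a) Over $\mathbb R[s,t]_{(s,t)}$ the zeros of $(sX_1-tX_2)^2+X_3^2+\dots+X_n^2$ are the
multiples of $(t,s,0,\dots,0)$. None is unimodular. Here $Q$ is not regular.

(b) Let $n\ge4$, and let $z\in\Pro^{n-1}_{\mathbb Q}$ be the closed point
$(1:\alpha:\alpha^2:0:\dots:0)$, where $\alpha^3=2$. Let $\Lambda$ be the affine space of
quadratic forms vanishing at $z$, and $\mathcal Q\to\Lambda$ the universal quadric. Let $R$ be
the local ring of $\Lambda$ at the form $X_1X_n$, and put $Q=\mathcal Q_R$. We claim that $Q$
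is regular, $Q(K)\ne\emptyset$ and $Q(R)=\emptyset$.

The three conjugates of $z$ are not collinear, so the forms in $\Lambda$ have no other common
zero. Thus $\mathcal Q-(\Lambda\times z)$ is a vector bundle over $\Pro^{n-1}-z$. Moreover $z$
is a smooth point of $\{X_1X_n=0\}$. Hence the restriction $\mathcal Q_0$ of $\mathcal Q$ to a
small neighbourhood $\Lambda_0$ of $X_1X_n$ is smooth over $\mathbb Q$, and $Q$ is regular.
The quadric $Q_K$ has a point of degree $3$, so it has a rational point by Springer's theorem.

By localization and homotopy invariance, $CH^{n-2}(\mathcal Q_0)$ is generated by
$[\Lambda_0\times z]$ and $h^{n-2}$, where $h$ is the hyperplane class. Let
$\Pi_i=\{X_i=0\}$, $i=1,n$, be the two components of the fibre over $X_1X_n$. The homomorphism
$c\mapsto\deg(c\cdot\Pi_n)-\deg(c\cdot\Pi_1)$ takes the values $3$ and $0$ on the generators.
An $R$-point would give a section over $\Lambda_0$, after shrinking $\Lambda_0$. A morphism of
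smooth varieties is smooth along any section. So this section would meet exactly one $\Pi_i$,
transversally, and its class would have the value $\pm1\notin3\ZZ$.
\end{exs}

\begin{proof}[Proof of Proposition \ref{index}]
Let $z$ be a closed point of $V_K$, of degree $a$.

\emph{First let $R$ be essentially of finite type over $\ZZ$, with infinite residue fields.}
We may take $V$ connected. Its fibres then have a constant pure dimension $r$. Let
$Z\subset V$ be the closure of $z$. It is a localization of an integral projective
$\ZZ$-scheme. So Corollary \ref{lci} gives a projective birational morphism $Y\to Z$, where
$Y$ is integral and its local rings are complete intersections. Clearly $Y_K=z$. Embed $Y$
over $V$ in the regular scheme $V\times\Pro^N$. The immersion is regular by
\cite[Theorem 21.2]{Ma}. Its codimension, computed at the generic point, is $r+N$. Lemma
\ref{move} gives $a\in\iota(V\times\Pro^N)\subset\iota(V)$.

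\emph{Now let $R$ be arbitrary.} Let $\mm_i$ be its maximal ideals, $d_i$ their heights, and
$d=\max d_i$. Let $R'$ be the semi-localization of $R[T_0,\dots,T_d]$ at the primes
$(\mm_i,T_1,\dots,T_{d-d_i})$. All its maximal ideals have height $d$, and $V'=V_{R'}$
satisfies the hypotheses of the Proposition.

For some non-zero $u\in R$ the point $z$ extends to a subscheme of $V_{R[1/u]}$ which is finite
locally free of degree $a$ over $R[1/u]$. By \cite[\S8, 11.2.6]{EGA} these data, extended to
$R'$, descend with their flatness and projectivity to a finitely generated subring
$R_0\subset R'$ containing $u$ and $T_0$. Factor the inclusion as $R_0\to A\to R'$ by Lemma
\ref{approx}, and let $V_A\subset\Pro^M_A$ be the resulting flat $A$-scheme. The maximal ideals
of $A$ are preimages of maximal ideals of $R'$. Their residue fields are infinite, because they
contain the transcendental element $T_0$. Every closed fibre of $V_A$ becomes a closed fibre of
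$V'$ after a field extension, so it is generically smooth.

We check that $V_A$ is regular. A closed point $x\in V_A$ is the image of a point $x'\in V'$.
By flatness, a minimal system of equations of $V_A$ at $x$ pulls back to a minimal system of
equations of $V'$ at $x'$. As $V'$ is regular, these equations are linearly independent in the
cotangent space of $\Pro^M_{R'}$ at $x'$. Hence they are so in that of the regular scheme
$\Pro^M_A$ at $x$, as required.

Since $u\ne0$ in $A$, the generic fibre of $V_A$ has a zero-cycle of degree $a$. By the first
case $a\in\iota(V_A)\subset\iota(V')$. The finitely many \'etale covers involved, and their
morphisms to $V^{sm}$, are defined over $R[T_0,\dots,T_d][1/h]$ for some $h$ which is non-zero
modulo each $\mm_i$. Pull them back to the algebras of Lemma \ref{points}. This gives
$Na\in\iota(V)$ for all large $N$, whence $a\in\iota(V)$.
\end{proof}

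\section{Appendix A: Lemmas on quadrics}

\begin{lem}\label{fibre}
Let $Q$ be regular and $Q(K)\ne\emptyset$. Then $q$ has a smooth zero over $k=R/\mm$ for every
non-zero maximal ideal $\mm$.
\end{lem}

\begin{proof}
We may assume $R$ local, with regular parameters $x_1,\dots,x_d$. Suppose there is no smooth
zero over $k$. Then all zeros of $q_k$ lie in the subspace
$W=\{w\in k^n: q(w)=0,\ b(w,-)=0\}$. Write $R^n=M'\oplus M''$ with $M''\otimes k=W$. Then $q$ is
anisotropic on $M'\otimes k$, we have $b(M',M'')\subset\mm$, and $q|_{M''}=\sum x_iq_i$ for
some quadratic forms $q_i$.

At a point of $\Pro(W)\subset Q_k$ the local equation of $Q$ is congruent to $\sum x_iq_i$
modulo the square of the maximal ideal. As $Q$ is regular, the $q_i$ have no common zero on
$\Pro(W)$. So $\{\sum t_iq_i=0\}\subset\Aff^d_k\times\Pro(W)$ is a vector bundle over
$\Pro(W)$, and its Chow groups are generated by powers of the hyperplane class. The same then
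holds for its generic fibre over $\Aff^d_k$. That fibre is a quadric, so all its zero-cycles
have even degree. Thus $\sum t_iq_i$ is anisotropic on $W\otimes k(t_1,\dots,t_d)$.

Let $O\subset K$ be the ring of the $\mm$-adic order valuation. It has uniformizer $x_1$ and
residue field $k(t_2/t_1,\dots,t_d/t_1)$, where $t_i/t_1$ is the class of $x_i/x_1$. Take a
unimodular zero $v'+v''\in M'_O\oplus M''_O$ of $q$. Anisotropy persists under purely
transcendental extensions, so $x_1$ divides $v'$. Hence $v''$ is unimodular, and
$q(v'')=-q(v')-b(v',v'')\in x_1^2O$. The reduction of $v''$ is then a non-trivial zero of
$\sum t_iq_i$, a contradiction.
\end{proof}

\begin{lem}\label{small}
The Main Theorem holds for $n\le3$.
\end{lem}

\begin{proof}
We may assume that $R$ is not a field. By Lemma \ref{fibre}, $q$ is non-zero modulo every
maximal ideal. Let $n=2$. The ring $R$ is factorial, so by Gauss's lemma $q$ is a product of
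two linear forms over $R$. They are unimodular, and either of them defines a section.

Let $n=3$. Then $Q$ is flat, and by Lemma \ref{fibre} each closed fibre is isomorphic to
$\Pro^1$ or is a pair of distinct rational lines. The closure $D$ of a $K$-point is a Cartier
divisor on $Q$, and $L=\OO(D)$ has degree one on the fibres.

Suppose that the fibre over $\mm$ is a pair of lines. Over the completion $\widehat R_\mm$ the
smooth zero lifts, so $q=xy-fz^2$. By regularity at the node, $f$ is a regular parameter. Over
the localization of $\widehat R_\mm$ at $(f)$, a discrete valuation ring flat over $R$, the
divisor $D$ becomes a section. So $L$ has non-negative degree on the generic members of the
two families of lines $\{x=f=0\}$ and $\{y=f=0\}$. Its degrees on the two lines over $\mm$ are
therefore $1$ and $0$.

It follows that on every closed fibre $H^1(L)=0$, and that $L$ has there a section which
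vanishes on no component. By base change and the Chinese remainder theorem these sections lift
to one section of $L$ on $Q$. Its zero scheme is finite and flat of degree one over $R$.
\end{proof}

In the rest of this appendix the rings are arbitrary semi-local rings.

\begin{lem}\label{points}
Let $h\in R[T_1,\dots,T_m]$ be non-zero modulo every maximal ideal. For all large $N$ there is
an \'etale algebra $S=R[t]/(P)$, with $P$ monic of degree $N$, such that $h$ takes a unit value
on $S^m$.
\end{lem}

\begin{proof}
Choose $P$ separable over each residue field, and irreducible over the finite ones. For large
$N$ each residue field of $S$ has more than $\deg h$ elements, so $h$ takes a non-zero value
over it. Now apply the Chinese remainder theorem.
\end{proof}

\begin{lem}\label{lift}
Let $q=xy+q''(z)$ over a semi-local ring $S$. Let $\mathfrak a$ be an ideal in the Jacobson
radical and $\bar v=(x,y,z)$ a smooth zero over $S/\mathfrak a$. Suppose that modulo each
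maximal ideal either $x\ne0$ or $q''\ne0$. Then $\bar v$ lifts to a smooth zero over $S$.
\end{lem}

\begin{proof}
If $x$ is a unit, lift $x$ and $z$ arbitrarily and put $y=-q''(z)/x$. To reduce to this case
we use the isometries
$$(x,y,z)\mapsto\bigl(x-b''(z,w)-yq''(w),\ y,\ z+yw\bigr),\qquad w\in S^{n-2},$$
where $b''$ is the polar form of $q''$. By the Chinese remainder theorem it is enough to choose
$w$ over each residue field. If $x\ne0$, take $w=0$. If $x=y=0$, then $b''(z,-)\ne0$, and a
suitable $w$ exists. Let $x=0$ and $y\ne0$. If $b''(z,w)+yq''(w)$ vanished for all $w$, then
$q''$ would be additive. This would give $b''=0$ and then $q''=0$, contrary to the hypothesis.
\end{proof}

For non-singular forms the next Lemma is a theorem of Gille and Neher \cite{GN}, which extends
\cite{PR} and \cite{Sc}. We adapt the same descent, going back to Springer, to forms which may
degenerate.

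\begin{lem}\label{springer}
Suppose that $q_k\cong xy+q''_k(z)$ with $q''_k\ne0$ over every residue field $k=R/\mm$. If $q$
has a smooth zero over a finite \'etale $R$-algebra $S$ of constant odd degree, then it has one
over $R$.
\end{lem}

\begin{proof}
The condition $q''_k\ne0$ means that $q_k$ is an irreducible polynomial. So it does not depend
on the splitting, and it persists under field extensions.

We first prove the statement for every algebra $S=R[t]/(P)$, \'etale or not, with $P$ monic of
odd degree $N$. Use induction on $N$, and let $N\ge3$. For each $k$ choose $z_k$ with
$c_k=q''_k(z_k)\ne0$. Let $y_k(t)$ be the remainder of $-c_kt^{2N-2}$ modulo $P$. Then
$$v_k(t)=(1,\ y_k(t),\ t^{N-1}z_k)$$
is a smooth zero over $k[t]/(P)$. By Lemma \ref{lift} the $v_k$ lift simultaneously to a smooth
zero over $S$. Represent it by $v(t)\in R[t]^n$ of degree at most $N-1$. Then $v(t)$ reduces to
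each $v_k(t)$, so the coefficient of $t^{2N-2}$ in $q(v(t))$ is a unit $c$. Thus
$q(v(t))=cPP_1$ with $P_1$ monic of degree $N-2$. The vector $v(t)$ is a smooth zero over
$R[t]/(P_1)$, because each $v_k(t)$ has $x=1$. The induction hypothesis applies.

Now let $S$ be \'etale of odd degree $r$. Fix a basis of $S$. The determinant of
$1,\theta,\dots,\theta^{r-1}$ is a polynomial in the coordinates of $\theta\in S$, and it is
non-zero modulo each maximal ideal. Lemma \ref{points} gives $S_1=R[t]/(P)$ of odd degree such
that $S\otimes_RS_1$ has a basis of powers over $S_1$. Apply the first part to
$S\otimes_RS_1$ over $S_1$, and then to $S_1$ over $R$.
\end{proof}

\section{Appendix B: a variant of the moving lemma}

For smooth $V$ the argument below is that of \cite[Lemma 2.1]{Tu}, which develops a
construction of Panin and Pimenov \cite{PP2}. We have to allow singular fibres.

\begin{lem}\label{move}
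Let $R$ be a regular semi-local domain with infinite residue fields. Let $V$ be flat and
projective over $R$, with fibres of pure dimension $r$, and let $V^{sm}$ be dense in every
closed fibre. Let $Y\subset V$ be a regular closed immersion of codimension $r$ with $Y_K$
finite. Then $\deg Y_K\in\iota(V)$.
\end{lem}

\begin{proof}
If $r=0$, then $V$ is finite \'etale and $Y$ is open and closed in it. So let $r\ge1$ and
$Y\neq\emptyset$.

We begin with a construction. Let $F\subset B\subset\Pro^N_R$ be closed subschemes and
$e\ge0$. Suppose that $B_K$ has pure dimension $r$, that $B-F$ is smooth over $R$ of relative
dimension $r$, and that the closed fibres of $F$ have dimension at most $r-1+e$. Put $B_0=B$,
and cut out $B_i\subset B_{i-1}$, $i=1,\dots,r$, by a hyperplane over $R$ which
\begin{itemize}
\item misses a chosen closed point in the closure of each associated point of $B_{i-1}$;
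\item misses the generic points of the closed fibres of $F\cap B_{i-1}$;
\item is transversal to the closed fibres of $B_{i-1}-F$.
\end{itemize}
These are conditions on the closed fibres. They can be met by Bertini's theorem and the Chinese
remainder theorem. Then $Y'=B_r$ is regularly immersed in $B$ with codimension $r$, and $Y'_K$
is finite of degree $\deg B_K$. If $e\ge1$, the closed fibres of $Y'$ have dimension at most
$e-1$. If $e=0$, then $Y'$ misses $F$ and is \'etale along its closed fibres. Being proper, it
is then finite \'etale over $R$.

Let $H$ be very ample on $V$. The construction with $B=V$, $F=V-V^{sm}$ and $e=0$ shows that
the degree $(H^r)$ of $V_K$ lies in $\iota(V)$.

Now argue by induction on the maximal dimension $e$ of the closed fibres of $Y$, for all $V$ at
once. Let $\pi\colon B\to V$ be the blow-up of $Y$. Its exceptional divisor $E$ is a
$\Pro^{r-1}$-bundle over $Y$. Embed $B$ in $\Pro^N_R$ by $m\pi^*H-E$ with $m$ large, and apply
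the construction to $F=E\cup\pi^{-1}(V-V^{sm})$. On $E_K$ the class $\pi^*H$ is trivial and
$-E$ restricts to $\OO(1)$. Therefore
$$\deg Y'_K=m^r(H^r)-\deg Y_K\equiv-\deg Y_K \pmod{\iota(V)}.$$
If $e=0$, then $Y'$ is finite \'etale and maps to $V^{sm}$, so we are done.

Let $e\ge1$. If a regular sequence $g_1,\dots,g_r$ defines $Y$ locally, a chart of $B$ is
defined in $\Aff^{r-1}_V$ by the regular sequence $g_j-u_jg_1$, $2\le j\le r$. So $\pi$ is a
local complete intersection morphism of relative dimension zero, and $B\subset V\times\Pro^N$
is a regular immersion of codimension $N$ \cite[B.7.6]{Fu}. Hence $Y'\subset V\times\Pro^N$ is
a regular immersion of codimension $r+N$. By induction
$\deg Y'_K\in\iota(V\times\Pro^N)\subset\iota(V)$.
\end{proof}

\section{Appendix C: Monomial Lemma}

Kawasaki \cite{Ka} constructed Cohen--Macaulay birational models. We need models whose local
rings are \emph{complete intersections}, that is, quotients of regular local rings by regular
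sequences, and we give a full proof of their existence. It combines the usual principalization
of monomial ideals by blow-ups of codimension two (see \cite{Go}) with expansions of the kind
used by MacLane \cite{ML} for key polynomials. Closing a finite set of polynomials under
division and treating its members by increasing degree is a device from the
Cohen--H\"ormander--Muchnik method of quantifier elimination.

A \emph{pair} $(Y,\DD)$ consists of an integral projective $\ZZ$-scheme $Y$ whose local rings
are complete intersections, and of a finite family $\DD$ of effective Cartier divisors with the
following property. At every $y\in Y$, local equations $d_1,\dots,d_r$ of the members through
$y$ form a regular sequence. Put $\bar\OO_y=\OO_y/(d_1,\dots,d_r)$, and let $|\DD|$ be the
union of the members.

A non-zero rational function $g$ is \emph{transversal} at $y$ if $g=g'd^\alpha$, where
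$\alpha\in\ZZ^r$ and the image of $g'\in\OO_y$ in $\bar\OO_y$ is not a zero divisor. It is
\emph{monomial} at $y$ if moreover $g'$ is a unit. When no point is named, the property is
required at all points.

Regular sequences in a local ring can be permuted, so $g'$ and the $d_j$, $j\ne i$, are not zero
divisors modulo $d_i$. Hence $\alpha$ is unique. The same expression shows that $g$ is
transversal near $y$. This has two consequences.
\begin{itemize}
\item If $g$ is transversal, the elements $g'$ define an effective Cartier divisor $T_g$,
possibly empty. Then $(Y,\DD\cup\{T_g\})$ is a pair, on which $g$ is a monomial with exponent
one along $T_g$.
\item The exponents of a monomial are locally constant along the members of $\DD$. Splitting
the members into connected components affects none of our notions. After doing so, the divisor
of a monomial is an integer combination of the members.
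\end{itemize}

An \emph{elementary blow-up} is the blow-up $\pi$ of the intersection of two members $D_1,D_2$.
The new family consists of the exceptional divisor $E$, of $\pi^*D_1-E$ and $\pi^*D_2-E$, and of
the pull-backs of the other members. A \emph{subdivision} $\pi\colon(Y',\DD')\to(Y,\DD)$ is a
composite of elementary blow-ups and splittings. It identifies $Y'-|\DD'|$ with $Y-|\DD|$.

\begin{lem}\label{subdiv}
{\rm(a)} A subdivision of a pair is a pair. If $\pi(y')=y$, the group of Laurent monomials in
$d_1,\dots,d_r$ has a basis $z_1,\dots,z_r$ such that $z_1,\dots,z_s$ are equations of the
members of $\DD'$ through $y'$, the other $z_i$ are units at $y'$, and $\bar\OO_{y'}$ is a
localization of the Laurent polynomial ring $\bar\OO_y[z_{s+1}^{\pm1},\dots,z_r^{\pm1}]$.
In particular a function monomial or transversal at $y$ remains so at $y'$.

{\rm(b)} Finitely many monomials become totally ordered by divisibility at every point of a
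suitable subdivision.

{\rm(c)} Let $T\in\DD$, and let $g\ne0$ be a finite sum of monomials whose exponents along $T$
are pairwise distinct at each point of $T$. On a subdivision which orders these monomials as in
{\rm(b)}, the function $g$ is transversal at every point over $T$.
\end{lem}

\begin{proof}
(a) The assertion is stable under composition. So consider one blow-up and a point $y$ of its
centre $\{d_1=d_2=0\}$. By symmetry we may assume that $y'$ lies in the chart
$\OO_y[u]/(d_1u-d_2)$. This is a domain whose local rings are complete intersections. Its
quotient by $d_1$ is $(\OO_y/(d_1,d_2))[u]$. Hence $d_1,d_3,\dots,d_r$ is a regular sequence
with quotient $\bar\OO_y[u]$, in which $u$ is not a zero divisor. The members through $y'$ have
equations $d_1,d_3,\dots,d_r$, together with $u$ if $u(y')=0$. So $d_1,d_3,\dots,d_r,u$ is the
required basis. The last claim follows from the flatness of $\bar\OO_y\to\bar\OO_{y'}$.

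(b) It suffices to treat two monomials. Let $\sum n_iD_i$ be the divisor of their ratio. Call
$(i,j)$ \emph{bad, of weight $n_i-n_j$}, if $D_i\cap D_j\ne\emptyset$ and $n_i>0>n_j$. We must
remove all bad couples. Blow up one of maximal weight. Its two divisors become disjoint, and
$E$ gets the coefficient $n_i+n_j$. If $n_i+n_j>0$ and $E$ forms a bad couple with the
transform of $D_l$, then $(i,l)$ was bad, and the new weight $n_i+n_j-n_l$ is less than
$n_i-n_l$. The case $n_i+n_j<0$ is symmetric. So no larger weight appears, and the number of
bad couples of the given maximal weight drops. The process therefore stops.

(c) Let $y'$ lie over $y\in T$. Write $g=\sum\varepsilon_jd^{\alpha_j}$ with
$\varepsilon_j\in\OO_y^\times$ and distinct $\alpha_j$. One term, say that with $j=0$, divides
all the others at $y'$. In the basis of (a) we get
$g=d^{\alpha_0}\sum\varepsilon_jz^{\gamma_j}$. Here the $\gamma_j$ are distinct, $\gamma_0=0$,
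and their first $s$ coordinates are non-negative. The image of the sum in $\bar\OO_{y'}$ is a
Laurent polynomial over $\bar\OO_y$ whose constant term is the unit $\varepsilon_0$. By McCoy's
theorem it is not a zero divisor.
\end{proof}

\begin{lem}\label{monomial}
Let $F$ be a finitely generated field and $\Phi\subset F^\times$ a finite set. There is a pair
with function field $F$ on which all elements of $\Phi$ are monomials.
\end{lem}

\begin{proof}
For a prime field take $\Spec\mathbb F_p$, or $\Spec\ZZ$ with finitely many primes. By induction
on the number of generators let $F=F_0(\theta)$, where the Lemma holds for $F_0$ and
$\theta\notin F_0$. We choose a finite set $\FF$ of non-zero polynomials in $F_0[t]$. If
$\theta=t$ is transcendental, take numerators and denominators of the elements of $\Phi$. If
$\theta$ has minimal polynomial $f$, take $f$ and the polynomials of degree less than $\deg f$
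which represent the elements of $\Phi$.

Enlarge $\FF$ so that it has the following property.
\begin{itemize}
\item[$(*)$] If $g,\varphi\in\FF$, $1\le\deg\varphi\le\deg g$, and $g=\sum g_j\varphi^j$ with
$\deg g_j<\deg\varphi$, then all non-zero $g_j$ belong to $\FF$.
\end{itemize}
A new polynomial of degree $e$ comes only from members $g,\varphi$ of degrees greater than $e$.
By descending induction on $e$, the enlarged set is finite. List its non-constant members as
$\varphi_1,\dots,\varphi_m$ in order of non-decreasing degree. In the algebraic case
$\varphi_m=f$, and all other members have smaller degree.

By induction and Lemma \ref{subdiv}(b), there is a pair $(S,\DD_S)$ with function field $F_0$
on which the non-zero coefficients of all members of $\FF$ are monomials, totally ordered by
divisibility at each point. Put $S^0=S-|\DD_S|$. We construct pairs $(Y_i,\DD_i)$,
$0\le i\le m$, with function field $F_0(t)$, such that
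\begin{itemize}
\item[(1)] the constants in $\FF$ and $\varphi_1,\dots,\varphi_i$ are monomials;
\item[(2)] $\varphi_{i+1},\dots,\varphi_m$ are transversal;
\item[(3)] $Y_i-|\DD_i|$ is the open subscheme $\{t\varphi_1\cdots\varphi_i\ne0\}$ of
$\Aff^1_{S^0}$.
\end{itemize}

Start with $\Pro^1_S$, equipped with the pull-back of $\DD_S$ and the divisor
$T=\{0\}\sqcup\{\infty\}$. Let $g=\sum a_jt^j\in\FF$. At a point $y\notin T$ over $s\in S$ the
ring $\bar\OO_y$ is a localization of $\bar\OO_s[t]$. Dividing $g$ by a coefficient which
divides all the others, we get a polynomial over $\OO_s$ having a coefficient $1$. So $g$ is
transversal at $y$. Along $T$ the non-zero terms $a_jt^j$ have distinct exponents. Lemma
\ref{subdiv} therefore gives $(Y_0,\DD_0)$ as a subdivision.

Given $(Y_{i-1},\DD_{i-1})$, add the divisor $T=T_{\varphi_i}$ to the family. This makes
$\varphi_i$ a monomial. Let $g=\varphi_l$ with $l>i$. Outside $T$ it is still transversal.
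Expand it as $g=\sum g_j\varphi_i^j$. By $(*)$ each non-zero $g_j$ is a constant in $\FF$ or one
of $\varphi_1,\dots,\varphi_{i-1}$. So it was a monomial before $T$ was added, and
$g_j\varphi_i^j$ is a monomial with exponent $j$ along $T$. Lemma \ref{subdiv}, applied to all
these terms, gives $(Y_i,\DD_i)$ as a subdivision.

In the transcendental case $(Y_m,\DD_m)$ is the required pair. In the algebraic case take the
divisor $Y=T_f\subset Y_{m-1}$. Its local rings are complete intersections. The local equations
of the members of $\DD_{m-1}$ restrict to regular sequences on $Y$. In particular
$Y-|\DD_{m-1}|$ is schematically dense in $Y$. By (3) it is an open subscheme of
$\{f=0\}\subset\Aff^1_{S^0}$, and it is non-empty because $f$ is prime to
$t\varphi_1\cdots\varphi_{m-1}$. The scheme $\{f=0\}$ is finite and flat over $S^0$ with generic
fibre $\Spec F$. Hence $Y$ is integral with function field $F$. With the restricted divisors it
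is a pair, and by (1) the elements of $\Phi$ are monomials on it.
\end{proof}

\begin{cor}\label{lci}
For every integral projective $\ZZ$-scheme $Z$ there is a projective birational morphism
$Y\to Z$ such that $Y$ is integral and its local rings are complete intersections.
\end{cor}

\begin{proof}
Let $(a_0:\dots:a_N)$ be the generic point of $Z\subset\Pro^N_\ZZ$, with $a_i$ in the function
field. By Lemmas \ref{monomial} and \ref{subdiv}(b), there is a pair $(Y,\DD)$ with this function
field on which the non-zero $a_i$ are totally ordered by divisibility at each point. They define
a morphism $Y\to\Pro^N_\ZZ$, which is birational onto $Z$.
\end{proof}

\section{Appendix D: Approximation Lemma}

For local rings the next Lemma follows from a theorem of Popescu \cite{Po}. A semi-local
factorization under additional hypotheses is \cite[Lemma 5.3]{Tu}. Our proof uses Newton's
method, as in N\'eron--Popescu desingularization, and the Jacobian criterion with a
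$p$-derivation due to Hochster--Jeffries \cite{HJ} and Saito \cite{Sa}.

\begin{lem}\label{approx}
Let $R$ be a regular semi-local domain whose maximal ideals all have height $d$, and let
$R_0\subset R$ be a finitely generated subring. The inclusion factors through a regular
semi-local domain $A$, essentially of finite type over $\ZZ$, whose maximal ideals are preimages
of maximal ideals of $R$.
\end{lem}

\begin{proof}
Map the polynomial ring $\ZZ[X_{a,j}: a\in R,\ j\in\mathbb N]$ onto $R$ by $X_{a,j}\mapsto a$.
Let $P$ be its localization at all elements which map to units, and let $J=\ker(P\to R)$. The
maximal ideals of $P$ are the preimages of those of $R$. The ring $P$ is the union of the
analogous localizations $P_\beta$ of $\ZZ[\beta]$, for finite sets $\beta$ of variables. Each
$P_\beta$ is regular and semi-local, and its maximal ideals are preimages of maximal ideals of
$R$.

Let $\qq\supset J$ be a prime of $P$. Call a finite sequence in $\qq P_\qq$ \emph{independent at
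$\qq$} if it is linearly independent in $\qq P_\qq/\qq^2P_\qq$. Let $P_{\beta,\qq}$ be the
localization of $P_\beta$ at $\qq\cap P_\beta$. The transition maps between these rings are
essentially smooth. So a sequence in $P_{\beta,\qq}$ is independent if and only if it is part of
a regular system of parameters of $P_{\beta,\qq}$. A \emph{new variable} is a variable
$X_{0,j}\in J$ which occurs in none of the elements chosen so far. Adjoining new variables to a
sequence preserves independence. Call a sequence in $J$ \emph{admissible} if it is independent
at all maximal ideals.

We prove the following by descending induction on $c$, for $0\le c\le d$.
\begin{itemize}
\item[$(S_c)$] Let $t=(t_1,\dots,t_c)$ lie in the Jacobson radical of $P$ and map to a regular
sequence in $R$. For every finite $I\subset J$ there is an admissible sequence $f$ with
$I\subset(f,t)$.
\end{itemize}
The Lemma follows from $(S_0)$. Indeed, let $I$ be the relations in a finite presentation of
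$R_0$, and put $A=P_\beta/(f)$ for large $\beta$. This ring is regular. It is a domain, since all
its maximal ideals contain the prime $\ker(A\to R)$.

Fix $t$ and $I$. Let $\qq_1,\dots,\qq_m\subset P$ be the preimages of the minimal primes of $tR$.

\medskip
\emph{Step 1. There is a sequence $g=(g_1,\dots,g_r)$ in $J$ such that, for every $j$, it is
independent at $\qq_j$ and $I\subset(g,t)P_{\qq_j}$.}

First work in $L=P_\qq$ for one prime $\qq=\qq_j$. Let $x=(x_1,\dots,x_c)$ lift a regular system
of parameters of $L/JL$. We claim that for each $k\ge0$ there is a sequence $g$ in $JL$ such that
$(x,g)$ is independent and $I\subset(g)+(x)^k$. For $k=0$ take $g$ empty. Given $g$ for $k$,
write each $a\in I$ as $\sum_{|\alpha|=k}a_\alpha x^\alpha$ modulo $(g)$. This sum vanishes in
the regular ring $L/JL$, so $a_\alpha\in\qq L$. Choose $\beta$ such that $P_{\beta,\qq}$ contains
$x$, $g$ and all $a_\alpha$, and extend $(x,g)$ to a regular system of parameters $(x,g,y)$ of
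that ring. Since $\qq L=(x)+JL$, we have $y\equiv g'$ modulo $(x)$ for a sequence $g'$ in $JL$.
Then $(x,g,g')$ is independent and generates an ideal containing all $a_\alpha$. So
$I\subset(g,g')+(x)^{k+1}$, and the claim follows.

Choose $k$ with $(x)^k\subset(t)+JL$, and enlarge $I$ so that $(x)^k\subset(t,I)$. The claim for
$k+1$ gives $(x)^k\subset(g,t)+(x)^{k+1}$. By Nakayama's lemma $(x)^k\subset(g,t)$, so
$I\subset(g,t)L$. Clearing denominators, we may take $g$ in $J$.

To treat all the primes together, choose $e_j\in P-\qq_j$ with $e_j\in(t,J)P_{\qq_l}$ for all
$l\ne j$. Enlarge $I$ so that $e_j\in(t,I)P_{\qq_l}$. Let $g^{(j)}$ be the sequence just
constructed for this $I$ at $\qq_j$. Adding new variables, we make all $g^{(j)}$ of the same
length. Put $g=\sum e_jg^{(j)}$. In $P_{\qq_l}$ we have
$g\equiv e_lg^{(l)}$ modulo $\qq_l\cdot(g^{(l)},t)$. So $g$ is independent at $\qq_l$, and
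$(g,t)=(g^{(l)},t)$ there by Nakayama's lemma. This completes Step 1.

For $c=d$ the $\qq_j$ are the maximal ideals of $P$, so Step 1 proves $(S_d)$. From now on let
$c<d$. We view sequences as columns, and write $I_r(H)$ for the ideal of $r\times r$ minors of a
matrix $H$.

\medskip
\emph{Step 2. There are a finite set $I'\subset J$ and an element $\rho$ of the Jacobson radical,
lying in no $\qq_j$, such that $\rho I\subset(g,t)$ and the following holds. If an ideal $\bb$
contains $t$, $I'$ and a sequence $f$, and if $g\equiv Hf$ modulo $\bb^2$, then
$\rho\in\bb+I_r(H)$.}

For fixed $I'$ the elements with the last property form an ideal $\mathfrak j$, which grows with
$I'$. Neither the Jacobson radical nor $((g,t):I)$ is contained in any $\qq_j$. By prime avoidance
it is enough to achieve $\mathfrak j\not\subset\qq$ for each $\qq=\qq_j$. Let $\partial$ denote
the row of partial derivatives with respect to the variables.

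Suppose that $P/\qq$ has characteristic zero. We have $\partial g\equiv H\,\partial f$ modulo
$\bb$, so $I_r(\partial g)\subset\mathfrak j$. By the Jacobian criterion
$I_r(\partial g)\not\subset\qq$.

Suppose that $P/\qq$ has characteristic $p$. Raising the variables to the $p$-th power defines a
ring homomorphism $\phi\colon P\to P/p^2P$. Define $\delta\colon P\to P/pP$ by
$\phi(a)=a^p+p\,\delta(a)$, and put $w(a)=(\delta(a),(\partial a)^{(p)})$. Here $(p)$ means that
every entry is raised to the $p$-th power. One has
$\delta(ab)=a^p\delta(b)+b^p\delta(a)$, and $\delta(a+b)\equiv\delta(a)+\delta(b)$ modulo $(ab)$.
Hence for every ideal $\bb$
\begin{equation}\label{semi}
w(ab+b')\equiv a^pw(b)+w(b')\pmod{(\bb,p)}\qquad(a\in P,\ b,b'\in\bb).
\end{equation}
The same holds in $P_\qq$. Choose a regular system of parameters $(p,h_1,\dots,h_s)$ of a ring
$P_{\beta,\qq}$ containing $g$. We have $w(p)=(1,0,0,\dots)$, and the rows $\partial h_i$ are
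linearly independent at $\qq$ because $\mathbb F_p$ is perfect. So the rows of $w(p,h)$ are
linearly independent at $\qq$. Now $g=C\cdot(p,h)$ with $C$ of rank $r$ at $\qq$. By \eqref{semi},
$w(g)\equiv C^{(p)}w(p,h)$ has rank $r$ at $\qq$. Let $\Delta\in P-\qq$ lift one of its
$r\times r$ minors.

For $\bb,f,H$ as in the statement, \eqref{semi} gives $w(g)\equiv H^{(p)}w(f)$ modulo $(\bb,p)$.
So $\Delta\in\bb+I_r(H)+(p)$. Since $\qq$ is minimal over $(t)+J$, there are $\sigma\notin\qq$
and $k$ with $\sigma p^k\in(t)+J$. Enlarge $I'$ so that $\sigma p^k\in(t,I')$. Then
$\sigma\Delta^k\in\mathfrak j$. This completes Step 2.

\medskip
\emph{Step 3. $(S_{c+1})$ implies $(S_c)$.}

As $R$ is Cohen--Macaulay, $(t,\rho)$ maps to a regular sequence in $R$. By $(S_{c+1})$ there is
an admissible $f$ such that $(f,t_1^2,\dots,t_c^2,\rho^4)$ contains $I'$ and $g$. Write
$$g\equiv Hf+\rho^4e\pmod{(t_1^2,\dots,t_c^2)}.$$
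Step 2 with $\bb=(f,t,\rho^2)$ gives $\rho\in I_r(H)+(f,t,\rho^2)$. Since $\rho$ is in the
Jacobson radical, $\rho\in I_r(H)+(f,t)$. By Cramer's rule there are a matrix $H'$ and a row
$\ell$ with
$$HH'\equiv(\rho+\ell f)\cdot\mathrm{Id}\pmod{(t)}.$$
The entries of $\rho^4e$ map into $tR$, hence so do those of $e$. From here on we work modulo
$(t)$, so we may assume that $e$ has entries in $J$.

Let $Z$ be a column of $r$ new variables. Define two sequences in $J$ by
$$f'=f+\rho^3H'Z,\qquad f''=e-Z+\rho^2(\ell H'Z)Z.$$
Modulo the square of any maximal ideal, $(f',f'')$ is congruent to $(f,e-Z)$. Since $Z$ does not
occur in $f$ or $e$, the sequence $(f',f'')$ is admissible. Modulo $(f',t)$ we have
$f\equiv-\rho^3H'Z$, and therefore
$$g\equiv-\rho^3(\rho-\rho^3\ell H'Z)Z+\rho^4e=\rho^4f''.$$
Thus $\rho I\subset(g,t)\subset(f',f'',t)$.

It remains to cancel $\rho$. Take $\beta$ so large that this inclusion holds in $P_\beta$, and
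let $D$ be the localization of $P_\beta/(f',f'')$ at a maximal ideal. It suffices to show that
$(t,\rho)$ is a regular sequence in $D$. The ring $D$ is regular and has a local homomorphism to
some completion $\widehat R_\mm$. By \cite[Theorem 1.1]{AFH} this homomorphism is the composite
of a flat local homomorphism $D\to D'$ of noetherian rings, with regular closed fibre, and a
surjection $D'\to\widehat R_\mm$. So $D'$ is regular, and the kernel of the surjection is
generated by a regular sequence $z$. Then $(z,t,\rho)$ is a regular sequence in $D'$. Hence
$(t,\rho)$ is regular in $D'$, and by faithful flatness it is regular in $D$.
\end{proof}

\end{document}
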